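# On Hydrodynamic Diffusion in the Large-System Limit of Two-Dimensional Sedimentation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-system limit of a random suspension of non-Brownian, inertialess point particles settling in a periodic two-dimensional cell. The density fluctuations converge to the solution of the Stokes-transport equation with white noise initial data. We prove that this singular problem has a global solution, which is pathwise unique among solutions whose laws have square-integrable densities with respect to white noise. Particle trajectories, velocity autocorrelations and time-dependent self-diffusivities therefore have limits at all times. These limits depend on the shape of the cell, but not on the polydispersity or on the short-range form of the hydrodynamic interaction. The vertical velocity variance always exceeds five times the horizontal one, and the constant five is sharp.

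## 1 Introduction

A basic problem of sedimentation is the irregular motion of the individual particles in a homogeneous suspension. Experiments show that this motion is diffusive and strongly anisotropic [2]. Kalthoff, Schwarzer, Ristow and Herrmann [1] reproduced the anisotropy in two-dimensional (2D) simulations of point particles coupled to the liquid by local drag forces. Their method rests on the assumption that the flow on the particle scale does not matter for the collective motion. The assumption is not obvious, because errors on small scales could spread to large ones in a finite time.

The theoretical approaches to such questions include (i) scaling arguments and statistical theories [3–6], (ii) rigorous estimates of the instantaneous velocities in a random configuration [7], (iii) mean-field limits, which lead to the Stokes-transport equation [8], and (iv) studies of randomly placed point vortices and related systems [10–13].

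Each leaves part of the problem open. The approaches (i) predict that velocity fluctuations and diffusivities grow with the system size, but their dynamical part is heuristic or numerical. The results (ii) are static. For a homogeneous suspension of $N$ particles the limit (iii) is trivial, since the particles disperse only on times longer by a factor $\sqrt N$. The associated well-posedness theory [9] concerns densities that are functions.

The work of class (iv) is closest to ours. Duerinckx and Jabin [11] reach the time scale $\sqrt N$, first noticed for plasmas in [10]. They characterize the limiting one-time law of a tagged particle by an infinite hierarchy. Their analysis requires a smooth interaction, which excludes the Stokeslet. For the singular vortex interaction, Albeverio and Cruzeiro [12] and Flandoli [13] construct white noise solutions. These are limits along subsequences, and the constructions give no uniqueness.

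Here we treat the singular 2D Stokeslet on the time scale $\sqrt N$. We prove pathwise uniqueness for the limit equation and convergence of the whole sequence, including the trajectories. Within the model described below, this proves the assumption of [1] and gives an exact scaling law for the diffusivities. We do not prove that the time-dependent diffusivities converge as $t\to\infty$.

The proof has two main steps. We show that the dynamics with a wavenumber cutoff $\Lambda$ amplifies perturbations by at most $\Lambda^{Ct}$, up to logarithms. We then gain a fixed power of $\Lambda$ in the cutoff error by a Gaussian integration by parts. Balancing such powers is an idea from Yudovich's theory [14], and the use of an invariant measure to reach all times follows Bourgain [15]. Uniqueness through a backward equation is also a known strategy, used for instance in [16]. Our compactness argument is that of [13].

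We describe the model and derive the estimates in Sec. 2. We then discuss particle trajectories (Sec. 3.1), diffusion constants (Sec. 3.2) and velocity fluctuations (Sec. 3.3).

## 2 Analytical Technique

### 2.1 Modeling assumptions

(i) As in [1], the particles are point-like and act on a liquid layer of viscosity $\eta$ and reference depth $z$. Unlike [1], we neglect inertia and contact forces, and we use a periodic cell of width $L_x$ and height $L_y$. The drag on particle $i$ then balances its buoyant weight $F_i$, which points in the $-y$ direction. A uniform pressure gradient carries the mean weight.

Let $\bar F$ be the root mean square of the $F_i$ and put $w_i=F_i/\bar F$. Our units of length, velocity and time are
$$L=\sqrt{L_xL_y},\qquad U=\sqrt N\,\bar F/(\eta z),\qquad L/U. \tag{1}$$
The cell becomes a torus $\mathbb T$ of area one and fixed aspect ratio $\gamma=L_y/L_x$. The periodic Stokeslet $K$ has the Fourier coefficients
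$$\hat K(k)=(k_xk_y,\,-k_x^2)/|k|^4,\qquad \hat K(0)=0 .$$

(ii) We leave the short-range form of the interaction unspecified. The equations of motion are
$$\dot X_i=\frac1{\sqrt N}\sum_{j\ne i}w_jK^N(X_i-X_j)+s_i . \tag{2}$$
Here $K^N\in W^{1,1}\cap L^2$ is any divergence-free field of mean zero, and the $s_i$ are constant vectors. Besides $\sum w_i^2=N$, we assume only that
$$\|K^N-K\|_2\to0,\qquad \max_i|s_i|\to0,\qquad \sup_{N,i}w_i<\infty. \tag{3}$$
This covers the exact Stokeslet, and also forces and velocities averaged over any length much smaller than $L$. The $s_i$ represent the slip and self-induced velocities. They are $O(N^{-1/2}\log N)$ when the averaging length is comparable to the particle spacing.

(iii) The initial positions are independent and uniform.

The vector field in (2) is divergence-free and of class $W^{1,1}$ on $\mathbb T^N$. It therefore generates a measure-preserving flow [17], which is the classical flow when $K^N$ is Lipschitz. Thus the positions are independent and uniform at every time.

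The density fluctuation is
$$\rho^N_t=N^{-1/2}\sum_j w_j(\delta_{X_j(t)}-1).$$
It satisfies $\mathbb E|\hat\rho_t^N(k)|^2=1$ for $k\neq0$. By the central limit theorem, its law in the Sobolev space $H^{-3}$ converges to the law $\mu$ of Gaussian white noise with zero spatial mean. We write $\xi$ for such a noise. It lies in $H^{-s}$ for every $s>1$, but it is not a measure.

### 2.2 Fluid model

The candidate for the limit is the Stokes-transport equation
$$\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad u=K*\rho. \tag{4}$$
To define the product, let $G$ be a divergence-free trigonometric polynomial of mean zero, and put $Q_G(\xi)=-\nabla\cdot(\xi\,(G*\xi))$. Wick's formula gives
$$\widehat{Q_G}(k)=-i\sum_q k\cdot\hat G(q)\,\hat\xi(q)\hat\xi(k-q),\qquad \mathbb E|\widehat{Q_G}(k)|^2\le2|k|^2\|G\|_2^2. \tag{5}$$
Hence $G\mapsto Q_G\in L^2(\mu;H^{-3})$ extends by continuity to $G\in L^2$. We set $Q=Q_K$.

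An *admissible solution* of (4) is a continuous $H^{-3}$-valued process with two properties. The law of $\rho_t$ is $f_t\mu$, where $\|f_t\|_{L^2(\mu)}$ is locally bounded in $t$. Moreover, almost surely,
$$\rho_t=\rho_0+\int_0^tQ(\rho_s)\,ds\qquad\text{for all }t\geq 0 .$$

Fix a smooth function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $P_j$ be the Fourier multiplier $\chi(2^{-j}|k|)$, and put $\Delta_0=P_0$ and $\Delta_j=P_j-P_{j-1}$. For $\Lambda=2^n$ with $n\ge1$, let $K_\Lambda=P_nK$ and $Q_\Lambda=Q_{K_\Lambda}$.

Constants denoted by $C$ or implied by $\lesssim$ never depend on $\Lambda$. We use the Bernstein and Moser inequalities and the paraproduct decomposition as in [18].

The cutoff dynamics is defined through its flow map $\Theta_t$:
$$\partial_t\Theta_t(a)=\big\langle\xi,\,K_\Lambda(\Theta_t(a)-\Theta_t(\cdot))\big\rangle,\qquad\Theta_0=\mathrm{id}. \tag{6}$$
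The right side is the finite sum $\sum_k\hat K_\Lambda(k)e^{ik\cdot\Theta_t(a)}\langle\xi,e^{-ik\cdot\Theta_t}\rangle$. Since $H^3$ is an algebra, it is a smooth function of $(\Theta_t-\mathrm{id},\xi)\in H^3\times H^{-3}$, bounded on bounded sets. The maximal solution therefore exists on an open set $\mathcal O\subset[0,\infty)\times H^{-3}$ and is smooth in $(t,\xi)$.

Define $S^\Lambda_t\xi$ by $\langle S^\Lambda_t\xi,\varphi\rangle=\langle\xi,\varphi\circ\Theta_t\rangle$. Then $\Theta_t$ is the area-preserving flow of the smooth field $K_\Lambda*S_t^\Lambda\xi$. Uniqueness for (6) gives the semigroup property of $S_t^\Lambda$. Put
$$W(t,\xi)=\int_0^t\|K_\Lambda*S^\Lambda_s\xi\|_2^2\,ds\quad\text{on }\mathcal O,\qquad W=\infty\quad\text{elsewhere}.$$

**Lemma 1.** *$W$ is continuous with values in $[0,\infty]$. For $\mu$-almost every $\xi$ the solution of (6) is global, and $S^\Lambda_t$ preserves $\mu$.*

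*Proof.* The velocity lies in a fixed finite-dimensional space. If $W$ stays bounded up to a finite time, then $\Theta_t$ stays bounded in $C^3$ and the solution can be continued. Thus $W\to\infty$ at a finite maximal time. Since $W$ is continuous on $\mathcal O$ and nondecreasing in $t$, the first claim follows.

Now take $K^N=K_\Lambda$, $w_i=1$ and $s_i=N^{-1/2}K_\Lambda(0)$ in (2). Then $\rho_t^N=S_t^\Lambda\rho_0^N$, and $\mathbb EW(t,\rho^N_0)=t\|K_\Lambda\|_2^2$. Letting $N\to\infty$ and using Fatou's lemma, we get $\mathbb EW(t,\xi)<\infty$.

Both $\rho_0^N$ and $\rho^N_t$ converge in law to $\mu$. The Fourier coefficients of $S_t^\Lambda\xi$ are continuous in $\xi$ on a set of full measure, so invariance follows from the continuous mapping theorem. ∎

### 2.3 Sensitivity to the initial data

Let $Y$ be the space $H^3$ with the norm
$$\|f\|_Y^2=\sum_k(1+|k|^2+\Lambda^{-4}|k|^6)|\hat f(k)|^2\asymp\sum_j\omega_j^2\,4^j\|\Delta_jf\|_2^2,\qquad\omega_j=\max(1,4^{j-n}).$$
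Below the cutoff this is equivalent to the $H^1$ norm. Let $Y^*$ be $H^{-3}$ with the dual norm.

The Cauchy–Schwarz inequality gives $\|f\|_\infty\lesssim\sqrt n\|f\|_Y$. Moser's inequality, duality and the bound $|\hat K|\le|k|^{-2}$ then give, respectively,
$$\|fg\|_Y\lesssim\sqrt n\|f\|_Y\|g\|_Y,\qquad\|fh\|_{Y^*}\lesssim\sqrt n\|f\|_Y\|h\|_{Y^*},\qquad\|K_\Lambda*h\|_Y\lesssim\|h\|_{Y^*}. \tag{7}$$

The growth rate of perturbations will be controlled by
$$B(\rho)=1+\|\nabla K_\Lambda*\rho\|_\infty+\Big(\sum_j r_j^2/\omega_j^2\Big)^{1/2},\qquad r_j=2^{-j}\|\Delta_j\rho\|_\infty.$$
Note that $\|\rho\|_{Y^*}\lesssim B(\rho)$. For a kernel $H$, define the commutator
$$C_H(\rho,f)=f\,(H*\rho)-H*(f\rho).$$

**Lemma 2.** *If $H$ is a component of $\nabla K_\Lambda$ or of $\Lambda^{-1}\nabla^2K_\Lambda$, then $\|C_H(\rho,f)\|_Y\lesssim B(\rho)\|f\|_Y$.*

*Proof.* In both cases $\hat H$ is a symbol of order $-1$, uniformly in $\Lambda$, supported in $|k|\le2\Lambda$. Therefore
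$$\|\Delta_lH\|_1\lesssim2^{-l},\qquad\big\||a|\,\Delta_lH\big\|_1\lesssim4^{-l},\qquad\|H*g\|_Y\lesssim\|g\|_2,$$
where $|a|$ is the distance to the origin in $\mathbb T$. Also $\|H*\rho\|_\infty\lesssim B$, by Bernstein's inequality in the second case. Put $d_j=2^j\|\Delta_jf\|_2$ and decompose
$$C_H(\rho,f)=\sum_{i\ge3}C_H(\Delta_i\rho,P_{i-3}f)+\sum_{j\ge3}C_H(P_{j-3}\rho,\Delta_jf)+\sum_{|i-j|\le2}C_H(\Delta_i\rho,\Delta_jf).$$

*First sum.* The $i$th term has its spectrum in $2^{i-2}\le|k|\le2^{i+2}$. It involves only the $\Delta_lH$ with $|l-i|\le3$, and it vanishes for $i>n+3$. We use
$$C_H(\varrho,g)(a)=\int H(b)\,[g(a)-g(a-b)]\,\varrho(a-b)\,db$$
together with $\|g-g(\cdot-b)\|_2\le|b|\,\|\nabla g\|_2$. The $L^2$ norm of the term is then at most $C2^{-i}r_i\|\nabla f\|_2$. By almost orthogonality, the $Y$ norm of the sum is at most $C(\sum_{i\le n+3}r_i^2)^{1/2}\|f\|_Y\lesssim B\|f\|_Y$.

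*Second sum.* The spectra again lie in dyadic annuli. We have
$$\|\Delta_jf\;P_{j-3}(H*\rho)\|_2\lesssim2^{-j}d_jB .$$
The term $H*(\Delta_jf\,P_{j-3}\rho)$ vanishes for $j>n+3$. Otherwise its $L^2$ norm is at most
$$C4^{-j}d_j\sum_{i\le j}2^ir_i\lesssim2^{-j}d_jB.$$
Almost orthogonality gives the bound $CB\|f\|_Y$.

*Third sum.* The term $\Delta_jf\,(H*\Delta_i\rho)$ vanishes for $i>n+2$ and has its spectrum in $|k|\lesssim2^j$. Its $Y$ norm is thus at most $Cd_jr_i$. Likewise,
$$\|H*(\Delta_jf\,\Delta_i\rho)\|_Y\lesssim\|\Delta_jf\,\Delta_i\rho\|_2\lesssim d_jr_i.$$
Finally, $\sum_{|i-j|\le2}d_jr_i\lesssim(\sum\omega_j^2d_j^2)^{1/2}(\sum r_i^2/\omega_i^2)^{1/2}\lesssim B\|f\|_Y$. ∎

For white noise, $B$ is of order $\log\Lambda$, and no higher power of the logarithm could be afforded below. To show this we use three standard facts [19].

(a) A centered stationary Gaussian field with variance $v^2$ and spectrum in $|k|\le2^{j+1}$ has an expected supremum norm of at most $Cv\sqrt{j+1}$. Indeed, by Bernstein's inequality it suffices to take the maximum over $C4^j$ grid points.

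(b) An almost surely finite measurable seminorm $b$ with $b(h)\le\kappa\|h\|_2$ satisfies $\mathbb Ee^{\lambda b(\xi)}\le\exp(\lambda\,\mathbb Eb(\xi)+\lambda^2\kappa^2/2)$.

(c) All $L^p$ norms with $1\le p<\infty$ are equivalent for such seminorms, and for Hilbert-space-valued polynomials of degree two in $\xi$.

The field $\nabla K_\Lambda*\xi$ has variance $O(n)$, and $2^{-j}\Delta_j\xi$ has variance $O(1)$. By (a) and (c),
$$\mathbb EB(\xi)\lesssim n+\Big(\sum_j(j+1)/\omega_j^2\Big)^{1/2}\lesssim n .$$
Moreover, $B(h)-1\lesssim\sqrt n\|h\|_2$, by the Cauchy–Schwarz and Bernstein inequalities. Hence
$$\|B\|_{L^p(\mu)}\lesssim_p n,\qquad\mathbb Ee^{\lambda B(\xi)}\le\Lambda^{C\lambda}\quad(0\le\lambda\le1). \tag{8}$$

Fix a smooth real function $\varphi$ and put $F(t,\xi)=\langle S^\Lambda_t\xi,\varphi\rangle$. Let $\psi=DF\in Y$ be its derivative with respect to $\xi$. Let $\|D^2F\|$ be the norm of the second derivative as a bilinear form on $Y^*$.

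**Lemma 3.** *There is a time $t_0>0$, independent of $\Lambda$ and $\varphi$, such that for $t\le t_0$*
$$\big\|\,\|\psi\|_Y\big\|_{L^8(\mu)}\lesssim_\varphi\Lambda^{1/10},\qquad\big\|\,\|D^2F\|\,\big\|_{L^8(\mu)}\lesssim_\varphi\Lambda^{11/10}.$$

*Proof.* In this proof let $t\le 1$, $\rho_s=S_s^\Lambda\xi$, $u=K_\Lambda*\rho$ and $\mathcal E=\exp\int_0^tB(\rho_s)\,ds$.

*Transport.* Suppose $(\partial_s+u\cdot\nabla)f=0$. We have $\|\nabla^lu\|_\infty\lesssim\Lambda^{l-1}B$ for $l=1,2,3$, and $\|\nabla^2f\|_2\lesssim\Lambda\|f\|_Y$. Differentiating the equation once and three times, and using $\nabla\cdot u=0$, we obtain
$$\big|\partial_s\|f\|_Y^2\big|\lesssim B\|f\|_Y^2.$$
Transport over a time interval $I$, in either direction, thus has norm at most $\exp(C\int_IB)$ on $Y$. By duality the same holds on $Y^*$.

*First variation.* Vary $\xi$ in two directions of unit norm in $Y^*$, with derivatives $\partial_1,\partial_2$. Let $h_1,h_2$ be these directions transported by $\Theta_s$. Put
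$$\zeta_1=(\partial_1\Theta_s)\circ\Theta_s^{-1},\qquad\zeta_2=(\partial_2\Theta_s)\circ\Theta_s^{-1},\qquad\zeta_{12}=(\partial_1\partial_2\Theta_s)\circ\Theta_s^{-1}.$$
All three vanish at $s=0$. Write $\mathcal C(\rho,\zeta)=\sum_\alpha C_{\partial_\alpha K_\Lambda}(\rho,\zeta^\alpha)$, where Greek indices run over $x,y$. Differentiation of (6) gives
$$(\partial_s+u\cdot\nabla)\zeta_1=\mathcal C(\rho,\zeta_1)+K_\Lambda*h_1,$$
and similarly for $\zeta_2$. Duhamel's formula, Lemma 2, (7) and Gronwall's inequality yield $\|\zeta_1\|_Y+\|\zeta_2\|_Y\lesssim\mathcal E^C$.

*Second variation.* A second differentiation gives
$$(\partial_s+u\cdot\nabla)\zeta_{12}=\mathcal C(\rho,\zeta_{12})+\mathcal C(h_1,\zeta_2)+\mathcal C(h_2,\zeta_1)+\sum_{\alpha,\beta}T_{\alpha\beta}.$$
Here, with $H=\partial_\alpha\partial_\beta K_\Lambda$,
$$T_{\alpha\beta}(a)=\big\langle\rho,\;H(a-\cdot)\,[\zeta_1^\alpha(a)-\zeta_1^\alpha]\,[\zeta_2^\beta(a)-\zeta_2^\beta]\big\rangle .$$
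Expanding the product shows that
$$T_{\alpha\beta}=\zeta_1^\alpha\, C_H(\rho,\zeta_2^\beta)+\zeta_2^\beta\, C_H(\rho,\zeta_1^\alpha)-C_H(\rho,\zeta_1^\alpha\zeta_2^\beta).$$
By Lemma 2 and (7), $\|T_{\alpha\beta}\|_Y\lesssim\Lambda\sqrt n\,B\,\mathcal E^C$. By (7) and Bernstein's inequality, the two terms containing $h_1,h_2$ have $Y$ norm at most $C\Lambda\sqrt n\,\mathcal E^C$. Since $\int_0^tB\le\mathcal E$, Gronwall's inequality gives $\|\zeta_{12}\|_Y\lesssim\Lambda\sqrt n\,\mathcal E^C$.

*Moments.* From $F=\langle\xi,\varphi\circ\Theta_t\rangle$ we have, at time $t$,
$$\partial_1F=\langle h_1,\varphi\rangle+\langle\rho_t,\zeta_1\cdot\nabla\varphi\rangle,$$
$$\partial_1\partial_2F=\langle h_1,\zeta_2\cdot\nabla\varphi\rangle+\langle h_2,\zeta_1\cdot\nabla\varphi\rangle+\langle\rho_t,\;\zeta_{12}\cdot\nabla\varphi+\nabla^2\varphi[\zeta_1,\zeta_2]\rangle.$$
Thus $\|\psi\|_Y\lesssim_\varphi\sqrt n\,B(\rho_t)\mathcal E^C$ and $\|D^2F\|\lesssim_\varphi n\Lambda\, B(\rho_t)\mathcal E^C$.

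Jensen's inequality, Lemma 1 and (8) give
$$\mathbb E\,\mathcal E^{\lambda}\le\mathbb Ee^{\lambda tB(\xi)}\le\Lambda^{C\lambda t}\qquad(0\le\lambda t\le1).$$
By Hölder's inequality, $\|B(\rho_t)\mathcal E^C\|_{L^8}\lesssim n\Lambda^{C't}$ for small $t$. It remains to choose $t_0$ small enough that also $C't_0\le1/20$. ∎

### 2.4 Removal of the cutoff

The rate of change of $F$ due to the omitted interaction is $\langle Q-Q_\Lambda,\psi\rangle$. Estimating the two factors separately gives only the growing bound $\Lambda^{1/10}$. The following lemma exploits a cancellation.

**Lemma 4.** *For $t\le t_0$, $\ \|\langle Q-Q_\Lambda,\psi\rangle\|_{L^2(\mu)}\lesssim_\varphi\Lambda^{-1/4}$.*

*Proof.* Let $G=K_{\Lambda'}-K_\Lambda$ with $\Lambda'>\Lambda$, and put
$$V=(G*\xi)\cdot\nabla\psi,\qquad R=\langle Q_G,\psi\rangle=\langle\xi,V\rangle.$$
By Fatou's lemma it suffices to prove $\mathbb ER^2\lesssim\Lambda^{-1/2}$ uniformly in $\Lambda'$.

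*Step 1: the identity $\mathbb ER^2=\mathbb E\,DR[V]$.* Since $F$ is defined only on $\mathcal O$, we localize with $\chi_M=\chi(W/M)$. By Lemma 1, this function is smooth and its support is a closed subset of $\mathcal O$. Thus $Z=\chi_MR$, extended by zero, is a smooth function of $\xi\in H^{-2}$.

The function $W$ is the time integral of a finite sum of squares of functions like $F$, each of which is Gaussian. Lemma 3 therefore shows, for fixed $\Lambda$, that
$$D\chi_M=O(1/M)\ \text{ in }L^4(\mu;H^3),\quad\text{uniformly in }t\le t_0. \tag{9}$$

Let $(e_l)$ be the orthonormal sine and cosine basis of the mean-zero functions. Let $\xi_l$ and $\partial_l$ be the corresponding coordinates and derivatives, and put $J_{lm}=\langle e_l,(G*\xi)\cdot\nabla e_m\rangle$. We sum over the $l,m$ whose wave vectors lie in a large ball. Gaussian integration by parts in $\xi_l$ gives
$$\sum_{l,m}\mathbb E[Z\,\xi_lJ_{lm}\,\partial_mF]=\sum_{l,m}\mathbb E\big[\partial_lZ\,J_{lm}\,\partial_mF+Z\,(\partial_lJ_{lm})\,\partial_mF+Z\,J_{lm}\,\partial_l\partial_mF\big].$$
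The last term sums to zero because $J$ is antisymmetric. The middle term sums to zero because $\sum_le_l\,(G*e_l)$ is constant in space and $\int\nabla e_m=0$.

As the ball grows, dominated convergence and Lemma 3 give $\mathbb E[ZR]=\mathbb E\,DZ[V]$. Letting $M\to\infty$ and using (9) proves the identity.

*Step 2: size of the omitted flow.* Write $G*\xi=\nabla^\perp\Psi$, with $\Psi$ of mean zero. We have $|\hat G(k)|\le|k|^{-2}$, and $\hat G(k)=0$ for $|k|<\Lambda$. Hence $\|G\|_2\lesssim\Lambda^{-1}$. Summing fact (a) over dyadic blocks, and using (5) and fact (c), we obtain in every $L^p(\mu)$ with $p<\infty$
$$\|G*\xi\|_\infty=O(\sqrt n\,\Lambda^{-1}),\qquad\|\Psi\|_\infty=O(\sqrt n\,\Lambda^{-2}),\qquad\|Q_G\|_{Y^*}=O(1). \tag{10}$$
The last bound uses $\sum_k|k|^2/(1+|k|^2+\Lambda^{-4}|k|^6)\lesssim\Lambda^2$.

*Step 3: the three terms.* Differentiation of $R$ gives
$$DR[V]=\|V\|_2^2+\langle\xi,(G*V)\cdot\nabla\psi\rangle+D^2F[Q_G,V].$$
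We bound the three expectations by Hölder's inequality, Lemma 3 and (10).

Since $\|V\|_2\le\|G*\xi\|_\infty\|\psi\|_Y$, the first is $O(n\Lambda^{-9/5})$.

For the second, take $s=11/10$, so that $H^s$ is an algebra. We have $\|G*V\|_{H^s}\lesssim\Lambda^{s-2}\|V\|_2$ and $\|\nabla\psi\|_{H^s}\lesssim\Lambda^s\|\psi\|_Y$. The term is thus at most $C\Lambda^{1/5}\|\xi\|_{H^{-s}}\|V\|_2\|\psi\|_Y$, whose expectation is $O(\sqrt n\,\Lambda^{-3/5})$.

For the third, note that $|\langle V,g\rangle|=|\int\Psi\,\nabla^\perp g\cdot\nabla\psi|$. Therefore $\|V\|_{Y^*}\le\|\Psi\|_\infty\|\psi\|_Y$. The term is at most $\|D^2F\|\,\|Q_G\|_{Y^*}\|\Psi\|_\infty\|\psi\|_Y$, whose expectation is $O(\sqrt n\,\Lambda^{-4/5})$.

All three are $O(\Lambda^{-1/2})$. ∎

**Lemma 5.** *Every admissible solution satisfies, for $t\le t_0$,*
$$\mathbb E\,\big|\langle\rho_t-S_t^\Lambda\rho_0,\varphi\rangle\big|\lesssim_\varphi\Lambda^{-1/4}\sup_{s\le t}\|f_s\|_{L^2(\mu)}.$$

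*Proof.* For $\xi\in H^{-2}$, the path $s\mapsto S^\Lambda_s\xi$ is differentiable in $H^{-3}$, with derivative $Q_\Lambda(\xi)$ at $s=0$. Differentiating $F(t+s,\xi)=F(t,S_s^\Lambda\xi)$ gives the backward equation
$$\partial_tF=\langle Q_\Lambda,\psi\rangle\qquad\text{for }(t,\xi)\in\mathcal O,\ \xi\in H^{-2}.$$

The function $\chi_MF$ is smooth on $[0,\infty)\times H^{-3}$, and $s\mapsto\rho_s$ is absolutely continuous in $H^{-3}$. The ordinary chain rule gives
$$\langle\rho_t,\varphi\rangle-(\chi_MF)(t,\rho_0)=\int_0^t\Big[\chi_M\langle Q-Q_\Lambda,\psi\rangle+F\,\big(D\chi_M[Q]-\partial_t\chi_M\big)\Big](t-s,\rho_s)\,ds.$$
The quantities $F$, $\|Q\|_{H^{-3}}$ and $\partial_tW$ have moments of all orders under $\mu$. By (9), the second term in the bracket is $O(1/M)$ in $L^2(\mu)$. We now use $\mathbb E|g(\rho_s)|\le\|f_s\|_{L^2(\mu)}\|g\|_{L^2(\mu)}$ and Lemma 4, and let $M\to\infty$. ∎

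## 3 Results and Discussion

### 3.1 Density fluctuations and particle trajectories

Trajectories are lifted from $\mathbb T$ to the plane. Path spaces carry the topology of locally uniform convergence.

**Theorem 1.** *There is a measurable map $\xi\mapsto(S_t\xi)_{t\ge0}\in C([0,\infty);H^{-3})$ with the following properties.*

*(i) Each $S_t$ preserves $\mu$, and $S_{t+s}=S_t\circ S_s$ holds $\mu$-almost surely.*

*(ii) If the law of $\rho_0$ has a density in $L^2(\mu)$, then $S_t\rho_0$ is an admissible solution of (4). Every admissible solution with initial value $\rho_0$ equals it almost surely, for all $t\geq0$.*

*(iii) For $\mu$-almost every $\xi$, the equation*
$$\dot X=u_t(X),\qquad u_t=K*S_t\xi, \tag{11}$$
*has a unique global solution from every starting point.*

**Theorem 2.** *Consider the particle system (2) under the assumptions of Sec. 2.1, and fix $m\geq1$.*

*(i) As $N\to\infty$, the process $(\rho^N_t,X_1(t),\dots,X_m(t))$ converges in law. The limit consists of $S_t\xi$ and $m$ solutions of (11), whose starting points are uniform and independent of each other and of $\xi$.*

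*(ii) Take two such sequences of systems on a common probability space, possibly with different $K^N$, $w_i$ and $s_i$. Put*
$$\varepsilon_N(t)=\|\rho^N_t-\tilde\rho^N_t\|_{H^{-3}}+\sum_{i\le m}|X_i(t)-\tilde X_i(t)|.$$
*If $\varepsilon_N(0)\to0$ in probability, then $\sup_{t\le T}\varepsilon_N(t)\to0$ in probability for every $T$.*

*Proof of Theorems 1 and 2.*

*Step 1: uniqueness.* Let $\rho$ be admissible and $t\le t_0$. By Lemma 5 and the Borel–Cantelli lemma, each Fourier coefficient of $\rho_t$ is the almost sure limit of the corresponding coefficient of $S_t^{2^n}\rho_0$.

The shifted process $\rho_{t_0+t}$ is again admissible, and $t_0$ does not depend on the solution. Iteration and continuity show that the whole path is a measurable function of $\rho_0$. This function is the same for all admissible solutions.

*Step 2: compactness.* For a divergence-free $G\in L^2$ of mean zero, put
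$$I_N(G)=\frac1N\sum_{i\ne j}w_iw_j\,G(X_i-X_j)\cdot\nabla\varphi(X_i).$$
The function $G(a-b)\cdot\nabla\varphi(a)$ has zero integral in each variable. Terms with different unordered pairs $\{i,j\}$ are therefore orthogonal, and
$$\mathbb E|I_N(G)|^2\le2\|G\|_2^2\,\|\nabla\varphi\|_2^2. \tag{12}$$
By (2),
$$\partial_t\langle\rho^N_t,\varphi\rangle=I_N(K^N)+N^{-1/2}\sum_iw_i\,s_i\cdot\nabla\varphi(X_i).$$
The last term has mean square at most $\max|s_i|^2\|\nabla\varphi\|_2^2$.

Applying these bounds to Fourier modes shows that $\rho^N$ is bounded in mean square in $H^1([0,T];H^{-5/2})$. This space embeds compactly in $C([0,T];H^{-3})$. Also, $\mathbb E|\dot X_i|^2$ is bounded. Hence the laws of $(\rho^N,X_1,\dots,X_m)$ are tight.

Let $(\rho,X_1,\dots,X_m)$ be a limit point. The tagged particles contribute only $O(N^{-1/2})$ to $\rho^N$. At each fixed time, $\rho_t$ therefore has law $\mu$, and the positions are uniform on $\mathbb T$ and independent of each other and of $\rho_t$.

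*Step 3: existence.* For fixed $\Lambda$,
$$I_N(K_\Lambda)=\langle Q_\Lambda(\rho^N),\varphi\rangle-\frac1N\sum_iw_i^2\,K_\Lambda(0)\cdot\nabla\varphi(X_i).$$
The last term tends to zero in mean square. The functional $\langle Q_\Lambda(\cdot),\varphi\rangle$ is continuous on $H^{-3}$. Using (12) with $G=K^N-K_\Lambda$, and then Fatou's lemma, we find
$$\mathbb E\Big|\langle\rho_t-\rho_0,\varphi\rangle-\int_0^t\langle Q_\Lambda(\rho_s),\varphi\rangle\,ds\Big|\lesssim_\varphi t\,\|K-K_\Lambda\|_2.$$
Letting $\Lambda\to\infty$ and using (5) shows that $\rho$ is admissible.

By Step 1 we may write $\rho_t=S_t\rho_0$. This defines maps that preserve $\mu$, and uniqueness gives the semigroup property. If $\rho_0$ has density $f_0$, the density of $S_t\rho_0$ is a conditional expectation of $f_0$, so its $L^2(\mu)$ norm is no larger. This proves Theorem 1(i) and (ii).

*Step 4: trajectories.* Put
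$$b_n=\|\nabla K_{2^n}*\xi\|_\infty+2^n\|(K-K_{2^n})*\xi\|_\infty.$$
The bounds (10) also hold for $\Lambda'=\infty$. By (8), (10) and fact (b), we have $\mathbb Ee^{b_n}\le e^{Cn}$. Therefore $\mu(b_n>(C+r)n)\le e^{-rn}$ for $r>0$, and $b_*=\sup_nb_n/n$ is integrable.

Choosing $2^{-n}$ comparable to $|a-a'|\le1/4$ gives
$$|u_t(a)-u_t(a')|\lesssim b_*(S_t\xi)\,|a-a'|\log\frac1{|a-a'|}.$$
By invariance, $b_*(S_t\xi)$ and $\|u_t\|_\infty$ are almost surely locally integrable in $t$. Osgood's theorem [18] proves Theorem 1(iii).

For the particles, independence gives
$$\big\|\dot X_i-(K_\Lambda*\rho^N_t)(X_i)\big\|_{L^2}\le\|K^N-K_\Lambda\|_2+o(1)\qquad(N\to\infty). \tag{13}$$
We integrate in time and let first $N\to\infty$, then $\Lambda\to\infty$, as in Step 3. Since $\mathbb E\|(K-K_\Lambda)*\xi\|_\infty\to0$, the limiting trajectories solve (11). All limit points thus have the same law, which proves Theorem 2(i).

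For two systems the joint laws are tight. In any limit point the initial data agree, and the paths are the same function of these data. This proves Theorem 2(ii). ∎

Theorem 2(ii) is a pathwise form of the short-scale assumption of [1]. Two computations with the same weights and initial positions, but different short-range interactions, produce asymptotically the same trajectories.

The conclusion persists if the initial positions are shifted by independent, identically distributed vectors of length at most $\ell_N\to0$. Indeed, each Fourier coefficient of $\rho_0^N$ then changes by at most $\min(2,|k|\ell_N)$ in root mean square. The shifts may be much larger than the particle spacing $N^{-1/2}$.

### 3.2 Diffusion constants

For $\alpha\in\{x,y\}$, define the mean square displacement and the time-dependent diffusivity by
$$M^N_\alpha(t)=\frac1N\sum_i\mathbb E\big[X_{i\alpha}(t)-X_{i\alpha}(0)\big]^2,\qquad D^N_\alpha=\frac12\,\frac{dM^N_\alpha}{dt}.$$
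The mean velocities $s_i$ tend to zero, so the laboratory and comoving frames give the same limits.

Let $X$ solve (11) from a uniform point independent of $\xi$. Put $v(t)=u_t(X(t))$ and $\Gamma_\alpha(t)=\mathbb E[v_\alpha(0)v_\alpha(t)]$.

**Theorem 3.** *The particle velocity autocorrelation converges to $\Gamma_\alpha(t)$ for every $t$. Locally uniformly in $t\geq0$,*
$$D^N_\alpha(t)\to D_\alpha(t):=\int_0^t\Gamma_\alpha(s)\,ds,\qquad M^N_\alpha(t)\to2\int_0^tD_\alpha(s)\,ds.$$
*The functions $\Gamma_\alpha$ and $D_\alpha$ depend on no parameter other than the aspect ratio $\gamma$.*

*Proof.* In $\mathbb E[\dot X_{1\alpha}(0)\dot X_{1\alpha}(t)]$, replace both velocities by the smoothed velocities $(K_\Lambda*\rho^N)(X_1)$. By (13), the error is $O(\|K-K_\Lambda\|_2)+o(1)$.

The smoothed velocities are continuous functions of $(\rho^N,X_1)$. Their fourth moments are bounded in $N$, because the weights are bounded. By Theorem 2 their correlation converges. Letting $\Lambda\to\infty$ gives the limit $\Gamma_\alpha(t)$.

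The particles may be relabeled for each $N$, so the convergence is uniform in the label. By stationarity,
$$D^N_\alpha(t)=\frac1N\sum_i\int_0^t\mathbb E[\dot X_{i\alpha}(0)\dot X_{i\alpha}(s)]\,ds.$$
The integrands are uniformly bounded, and dominated convergence completes the proof. ∎

To compare with [1], consider equal spheres of radius $\bar r$ and Stokes velocity $V_S$. Take $z=2\bar r$ and fix the solid fraction $\Phi=N\pi\bar r^2/L^2$. Then $\bar F=6\pi\eta\bar rV_S$, and (1) gives $U=3\sqrt{\pi\Phi}\,V_SL/\bar r$.

Measure the time $t^*$ in units of $\bar r/V_S$ and the diffusivities $D^*_\alpha$ in units of $\bar rV_S$. Theorem 3 becomes
$$\lim_{L/\bar r\to\infty}\Big(\frac{\bar r}{L}\Big)^2D^*_\alpha(t^*)=3\sqrt{\pi\Phi}\;D_\alpha\big(3\sqrt{\pi\Phi}\;t^*\big). \tag{14}$$

This is an exact 2D form of the scaling $D\sim UL$ suggested by Hinch's argument [4]. It also applies to the slope of the mean square displacement over any fixed time window, which is how the diffusivities are read off in [1]. In the limit, the solid fraction enters the ratio $D^*_y/D^*_x$ only through the unit of time.

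### 3.3 Velocity fluctuations

The limiting velocity variances are $\sigma_\alpha^2=\Gamma_\alpha(0)=\sum_k|\hat K_\alpha(k)|^2$. In physical units the fluctuations are $U\sigma_\alpha\propto L$, which is the 2D form of the Caflisch–Luke growth [3]. We now determine their anisotropy and relate it to that of the diffusivities. Put
$$A_\alpha^2=2\sum_{p,q}|p\cdot\hat K(q)|^2\,\big|\hat K_\alpha(p)-\hat K_\alpha(p+q)\big|^2.$$

**Theorem 4.** *(i) For every aspect ratio, $\sigma_y^2>5\sigma_x^2$. Moreover, $\sigma_y^2/\sigma_x^2\to5$ as $\gamma\to\infty$.*

*(ii) The constants $A_\alpha$ are finite, and for all $t\ge0$*
$$\sigma_\alpha^2t-A_\alpha^2t^3/6\le D_\alpha(t),\qquad|D_\alpha(t)|\le\sigma_\alpha^2t.$$
*In particular, $D_y(t)>5|D_x(t)|$ whenever $0<t^2<6(\sigma_y^2-5\sigma_x^2)/A_y^2$.*

*Proof.* (i) The wave vectors are $k=2\pi\sqrt\gamma\,(m,l/\gamma)$ with $m,l\in\mathbb Z$. Those with $m=0$ do not contribute. With $s=l/(\gamma|m|)$,
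$$|\hat K_y|^2=\frac{(1+s^2)^{-4}}{16\pi^4\gamma^2m^4},\qquad|\hat K_x|^2=s^2|\hat K_y|^2.$$
For $\theta\ge0$, the residue theorem gives
$$\int_{\mathbb R}\frac{e^{i\theta s}\,ds}{(1+s^2)^4}=\frac\pi{48}e^{-\theta}g_y(\theta),\qquad\int_{\mathbb R}\frac{s^2e^{i\theta s}\,ds}{(1+s^2)^4}=\frac\pi{48}e^{-\theta}g_x(\theta),$$
where $g_y=15+15\theta+6\theta^2+\theta^3$ and $g_x=3+3\theta-\theta^3$. Poisson summation over $l$ yields
$$\sigma_\alpha^2=\frac1{384\pi^3\gamma}\sum_{m\ge1}\frac1{m^3}\sum_{j\in\mathbb Z}e^{-2\pi\gamma m|j|}\,g_\alpha(2\pi\gamma m|j|). \tag{15}$$
The inequality follows from $g_y-5g_x=6\theta^2(1+\theta)$. As $\gamma\to\infty$, the terms with $j=0$ dominate, and their ratio is $15/3$.

(ii) Let $v_\Lambda(t)=(K_\Lambda*\rho_t)(X(t))$ with $\rho_t=S_t\xi$. From (4), (11) and $q\cdot\hat K(q)=0$ we obtain
$$\dot v_\Lambda=i\sum_{p,q}\big(p\cdot\hat K(q)\big)\big[\hat K_\Lambda(p)-\hat K_\Lambda(p+q)\big]\,\hat\rho_t(p)\hat\rho_t(q)\,e^{i(p+q)\cdot X(t)}.$$
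The coefficients vanish if $p$, $q$ or $p+q$ is zero. At a fixed time, $\rho_t$ is a white noise independent of the position $X(t)\in\mathbb T$. Wick's formula therefore bounds $\mathbb E\dot v_{\Lambda\alpha}^2$ by twice the sum of the squared coefficients.

For $|q|\le|p|/2$, the mean value theorem bounds a squared coefficient by $C|q|^{-2}|p|^{-4}$. For $|q|>|p|/2$, the identity $p\cdot\hat K(q)=(p+q)\cdot\hat K(q)$ gives the bound $C|q|^{-4}(|p|^{-2}+|p+q|^{-2})$. Both bounds are uniform in $\Lambda$ and summable over their regions.

Hence $A_\alpha<\infty$, and letting $\Lambda\to\infty$ gives
$$2\big(\sigma_\alpha^2-\Gamma_\alpha(t)\big)=\mathbb E|v_\alpha(t)-v_\alpha(0)|^2\le A_\alpha^2t^2.$$
Also $|\Gamma_\alpha|\le\sigma_\alpha^2$. Integration in time proves (ii). ∎

The leading terms of (15) give $\sigma_y^2/\sigma_x^2\approx7.4$ for a square cell. For $\gamma=2$, the shape used in [1], the ratio is within one percent of $5$. The simulations of [1] found the smaller values $\sigma_y/\sigma_x\approx1.3$ to $1.5$, compared with $\sqrt5\approx2.2$ here. They include walls, contacts and inertia, so the numbers are not directly comparable.

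## 4 Conclusions and Outlook

A random 2D suspension of inertialess point particles has a unique large-system limit on the time scale of hydrodynamic dispersion. The limit is a deterministic, measure-preserving flow acting on white noise. It determines (i) the particle trajectories, (ii) the velocity autocorrelations and (iii) the self-diffusivities at all finite times, independently of the polydispersity and of the short-range interaction.

We have not shown that $D_\alpha(t)$ has a finite, positive limit as $t\to\infty$, and the inequality $D_y>5|D_x|$ is proved only on the interval given in Theorem 4. Walls, contact forces, inertia and grid interpolations that are not exactly divergence-free lie outside the model. They need not preserve the independence of the particle positions, on which the proof relies. Hindered settling is a correction of order $V_S\ll U$ and does not appear in this limit.

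The estimates use only that $\hat K$ is a divergence-free symbol of order $-2$ in two dimensions. In three dimensions the strain rate at wavenumber $\Lambda$ grows like $\Lambda^{1/2}$. The bound (8) then fails, and a different argument would be needed.
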